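\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label={\upshape(\roman*)},leftmargin=2pc}

\newcommand{\HH}[1]{\mathrm{H}(#1)}
\newcommand{\Col}[2]{\mathrm{Col}(#1,#2)}
\newcommand{\Set}[2]{\{#1\mid #2\}}
\newcommand{\Pc}[1]{\mathcal{P}_{\omega_1}(#1)}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\VV}{\mathrm{V}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\BBB}{\mathbb{B}}
\newcommand{\CCC}{\mathbb{C}}
\newcommand{\DDD}{\mathbb{D}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\Tow}[1]{\mathbb{Q}_{{<}#1}}
\newcommand{\calS}{\mathcal{S}}
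\newcommand{\calU}{\mathcal{U}}

\title[$\Sigma_2$-definability over $\HH{\omega_2}$]{$\Sigma_2$-definability over $\HH{\omega_2}$ and $\Sigma^2_2$-absoluteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\Sigma_2$-theory of $\HH{\omega_2}$ after a supercompact cardinal is Levy collapsed to $\omega_2$. It consists of all $\Sigma_2$-statements, with real and universally Baire parameters, that hold in some forcing extension. Given a proper class of supercompact cardinals, it follows that a strong form of generic diamond decides all $\Sigma^2_2$-sentences, just as $\CH$ decides all $\Sigma^2_1$-sentences. This is the $\Sigma^2_2$-absoluteness proposed by Woodin, with $\Col{\omega_1}{\RRR}$ replaced by a larger $\sigma$-closed collapse. We also show that, in the Levy collapse, every set of reals that is $\Sigma_2$-definable over $\HH{\omega_2}$ from a real is universally Baire. In particular, no well-ordering of the reals has such a definition there.
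\end{abstract}

\maketitle

\section{Introduction}

Large cardinals do not fix the theory of $\HH{\omega_2}$, but they control the simplest definitions over this structure. L\"ucke, Schindler and Schlicht \cite{LSS} used iterated generic ultrapowers to analyse $\Sigma_1$-formulas with parameter $\omega_1$. From a measurable cardinal above a Woodin cardinal, they proved that such formulas define only $\Sigma^1_3$-sets of reals, never define a well-ordering of the reals, and are absolute for small forcing. Further results of this kind appear in \cite{LM}. This paper is about the next level of complexity.

\begin{definition}
A \emph{$\Sigma_2$-statement} is an assertion of the form
$$\langle\HH{\omega_2},\in,U\rangle\models\varphi(x),$$
where $\varphi$ is a $\Sigma_2$-formula, $x$ is a real and $U$ is a universally Baire set of reals. In a generic extension, it is evaluated in the $\HH{\omega_2}$ of that extension, with the canonical reinterpretation of $U$. It is \emph{forceable} if some partial order forces it.
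\end{definition}

Under $\CH$, the $\Sigma_2$-sentences about $\HH{\omega_2}$ correspond to the $\Sigma^2_2$-sentences of third-order arithmetic. The two neighbouring classes of sentences are well understood. Woodin proved that, if there is a proper class of measurable Woodin cardinals, then $\CH$ implies every forceable $\Sigma^2_1$-sentence (see \cite[Section 3.2]{Larson}). Given a proper class of Woodin cardinals, his axiom $(*)$ implies every forceable $\Pi_2$-sentence about $\HH{\omega_2}$ \cite{WoodinBook}, and Asper\'o and Schindler \cite{AS} derived $(*)$ from $\mathsf{MM}^{++}$.

At the level of $\Sigma_2$, large cardinals and $\CH$ are not enough. Abraham and Shelah \cite{AbSh} showed that a small forcing can add a $\Delta^2_2$-well-ordering of the reals without adding reals. Woodin \cite{WoodinICM} proposed that the role of $\CH$ might be taken by \emph{generic diamond} $\Diamond_G$, the assertion that forcing with $\Col{\omega_1}{\RRR}$ does not change the $\Sigma_2$-theory of $\HH{\omega_2}$ (see also \cite{KW}). Positive results were obtained for statements expressible in Magidor--Malitz logic \cite{FKLM}. The closest earlier result is Woodin's $\Sigma^2_2$-maximality theorem, presented in \cite{KLZ}. Given a measurable Woodin cardinal $\delta$, it produces one extension that satisfies all $\Sigma^2_2$-sentences which can be forced together with $\CH$ by a partial order in $\VV_\delta$. That extension is built for this purpose and collapses $\omega_1$. Our main result shows that the usual $\sigma$-closed collapse suffices.

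\begin{theorem}\label{thm:max}
If $\delta$ is a supercompact cardinal, then $\Col{\omega_1}{{<}\delta}$ forces every forceable $\Sigma_2$-statement.
\end{theorem}

The proof also extends the regularity results of \cite{LSS} to $\Sigma_2$-definitions. By \cite{AbSh}, the collapse cannot be omitted from the next theorem.

\begin{theorem}\label{thm:ub}
Let $\delta$ be a supercompact cardinal, let $U$ be universally Baire and let $K$ be $\Col{\omega_1}{{<}\delta}$-generic over $\VV$. In $\VV[K]$, every set of reals that is $\Sigma_2$-definable over $\langle\HH{\omega_2},\in,U\rangle$ from a real is universally Baire. In particular, no well-ordering of the reals is definable in this way.
\end{theorem}

Let $\Diamond_\sigma$ be the assertion that $\sigma$-closed forcing does not change the parameter-free $\Sigma_2$-theory of $\HH{\omega_2}$. This principle implies $\Diamond_G$, and hence $\Diamond$ and $\CH$. It is a small fragment of the closed maximality principles of \cite{Fuchs}. Provably in $\ZFC$, it is forced by $\Col{\omega_1}{\lambda}$ for all large $\lambda$ (see Section \ref{sec:closed}).

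\begin{theorem}\label{thm:abs}
Assume that there is a proper class of supercompact cardinals.
\begin{enumerate}
\item Let $W$ be a generic extension of $\VV$. A $\Sigma_2$-statement with parameters from $\VV$ is forceable over $\VV$ if and only if it is forced over $W$ by $\Col{\omega_1}{\lambda}^W$ for all sufficiently large $\lambda$.
\item Any two generic extensions of $\VV$ that satisfy $\Diamond_\sigma$ satisfy the same $\Sigma^2_2$-sentences.
\end{enumerate}
\end{theorem}

In the terminology of \cite{KW}, the second part says that $\ZFC+\Diamond_\sigma$ is $\Omega$-complete for $\Sigma^2_2$-sentences. We do not know whether $\Diamond_\sigma$ can be weakened to $\Diamond_G$, so Woodin's proposal remains open in its original form. The class of statements in Theorem \ref{thm:max} cannot be enlarged in the obvious ways. Subsets of $\omega_1$ cannot be allowed as parameters, since stationary sets can be destroyed by forcing. A predicate for the nonstationary ideal cannot be allowed either, by a theorem of Larson and Shelah \cite{LaSh}.

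We briefly describe the proof. Suppose that a set $C\subseteq\omega_1$ witnesses a $\Sigma_2$-statement in an extension $\VV[h]$. Over $\VV$, we add an imitation of $C$ by forcing with countable elementary submodels of $\VV_{\delta+\omega}$, equipped with generic filters and ordered by end-extension. If this imitation is forced to have a counterexample, then we construct a counterexample to $C$ inside $\VV[h]$. The construction is a recursion along a chain of end-extensions, as in Woodin's proof of $\Sigma^2_1$-absoluteness and in \cite{KLZ}. The difficulty is that the conditions which decide the counterexample need not resemble the true universe. We overcome it by using that \emph{every} cofinal set of countable elementary submodels of $\VV_{\delta+\omega}$ is stationary. Supercompactness then turns dense sets of conditions into conditions of the stationary tower.

Section \ref{sec:closed} gives a normal form for $\Sigma_2$-statements, and Section \ref{sec:tower} collects the facts about the stationary tower that we need. In Section \ref{sec:models}, we define the $\sigma$-closed forcing and prove the main lemma about it. Theorem \ref{thm:max} is proved in Section \ref{sec:max}, and the other two theorems in Section \ref{sec:applications}. Section \ref{sec:questions} lists some questions.

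\section{$\Sigma_2$-statements and $\sigma$-closed forcing}\label{sec:closed}

Reals are subsets of $\omega$. A pair $\langle T,T'\rangle$ of trees is \emph{$\lambda$-complementing} if $p[T]$ and $p[T']$ are complements of each other in every extension by a partial order of size at most $\lambda$. A set $U$ of reals is \emph{$\lambda$-universally Baire} if $U=p[T]$ for such a pair, and \emph{universally Baire} if this holds for all $\lambda$. Its reinterpretation in a generic extension is $p[T]$, for any sufficiently complementing pair. By \cite[Theorem 2.1]{FMW}, a set is $\lambda$-universally Baire if and only if its preimage under every continuous map from ${}^\omega\lambda$ to the reals has the Baire property.

For the rest of the paper, fix a $\Sigma_2$-formula $\varphi(v)$ and a universally Baire set $U$. We write $\varphi(x)$ for the corresponding $\Sigma_2$-statement, and we use the letter $U$ also for its reinterpretations.

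\begin{lemma}\label{lem:normal}
There is a universal first-order sentence $\sigma$, depending only on $\varphi$, for which $\ZFC$ proves the following. The statement $\varphi(x)$ holds if and only if there is $A\subseteq\omega_1$ with $A\cap\omega=x$ such that no tuple $\vec f=\langle f_0,\ldots,f_m\rangle$ of finitary functions on $\omega_1$ has both of these properties:
\begin{enumerate}
\item $\langle\omega_1,<,A,\vec f\,\rangle\models\sigma$.
\item For all $\alpha<\omega_1$, we have $\Set{n<\omega}{f_0(\alpha,n)=0}\in U$ if and only if $f_1(\alpha)=0$.
\end{enumerate}
\end{lemma}

We call a tuple with these two properties a \emph{counterexample to $A$}.

\begin{proof}
Write $\varphi(v)$ as $\exists y\,\forall z\,\psi(v,y,z)$ with $\psi$ bounded, and code elements of $\HH{\omega_2}$ by subsets of $\omega_1\setminus\omega$ in the usual way. There is a $\Sigma_1$-formula $\chi(\omega_1,A)$ saying that either $A\setminus\omega$ is not a code, or it codes a set $y$ with $\exists z\,\neg\psi(A\cap\omega,y,z)$. Then $\varphi(x)$ holds if and only if $\chi(\omega_1,A)$ fails for some $A$ with $A\cap\omega=x$.

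Now $\chi(\omega_1,A)$ holds if and only if it holds in $\langle t,\in,U\cap t\rangle$ for some transitive set $t$ of size $\omega_1$ with $\omega_1,A\in t$. A copy of such a structure on $\omega_1$ is described by a relation $E$, elements $w,a$ and functions $r,c,f_0,f_1$ that satisfy (ii) and the following first-order conditions.
\begin{itemize}
\item $E$ is extensional, and $r(\alpha,\xi)<r(\alpha,\eta)$ whenever $\xi,\eta<\alpha$ and $\xi\mathrel{E}\eta$.
\item The set of $E$-predecessors of $w$ is $E$-transitive, and $c$ is an isomorphism of $\langle\omega_1,<\rangle$ onto it. The set of $E$-predecessors of $a$ is $c[A]$.
\item Let $P$ be the set of $\alpha$ whose $E$-predecessors all lie in $c[\omega]$. If $\alpha\in P$ and $n<\omega$, then $f_0(\alpha,n)=0$ if and only if $c(n)\mathrel{E}\alpha$.
\item $\langle\omega_1,E,\Set{\alpha\in P}{f_1(\alpha)=0}\rangle\models\chi(w,a)$.
\end{itemize}
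Note that a function $r$ as above exists if and only if $E$ is well-founded. We obtain $\sigma$ by replacing $E$, $w$ and $a$ by functions and adding Skolem functions.
\end{proof}

\begin{lemma}\label{lem:persist}
If $\varphi(x)$ holds, then it holds in every $\sigma$-closed forcing extension.
\end{lemma}

\begin{proof}
Suppose that a condition forces that there is a counterexample to a set $A$ from the ground model. Choose a descending $\omega_1$-sequence below it whose $\alpha$-th term decides the counterexample on all arguments below $\alpha$. Each instance of $\sigma$ and of clause (ii) involves only countably many values, and the forcing does not change $U$. So the decided values form a counterexample to $A$ in the ground model.
\end{proof}

If $\CCC$ is $\sigma$-closed and $\lambda\geq|\CCC|$ is infinite, then $\CCC\times\Col{\omega_1}{\lambda}$ is forcing equivalent to $\Col{\omega_1}{\lambda}$ (see \cite[Section 14]{Cummings}). By Lemma \ref{lem:persist}, a $\Sigma_2$-statement that is forced by some $\sigma$-closed partial order is therefore forced by $\Col{\omega_1}{\lambda}$ for all large $\lambda$. In particular, these collapses force $\Diamond_\sigma$. We define
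$$S=\Set{x\subseteq\omega}{\text{some $\sigma$-closed partial order forces $\varphi(x)$}}.$$

From now on, $\delta$ denotes a supercompact cardinal. Recall that $\delta$ is a Woodin cardinal and a limit of Woodin cardinals, and that $\VV_\delta\prec_{\Sigma_2}\VV$ (see \cite{Kanamori}).

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item If $\varphi(x)$ is forceable, then it is forced by a partial order in $\VV_\delta$. If $x\in S$, then this partial order can be chosen $\sigma$-closed.
\item If $K$ is $\Col{\omega_1}{{<}\delta}$-generic over $\VV$, then $S$ is the set of all reals $x$ such that $\varphi(x)$ holds in $\VV[K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The existence of a ($\sigma$-closed) partial order $\CCC$ and a $|\CCC|$-complementing pair for $U$ such that $\CCC$ forces $\varphi(x)$ is a $\Sigma_2$-property of $x$ and $U$ in $\VV$.

(ii) The collapse is $\sigma$-closed, which gives one inclusion. The other follows from (i), Lemma \ref{lem:persist} and the above absorption property.
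\end{proof}

\section{The stationary tower}\label{sec:tower}

The \emph{countable stationary tower} $\Tow{\gamma}$ consists of all $a\in\VV_\gamma$ that are stationary in $\Pc{\bigcup a}$. We have $b\leq a$ if $\bigcup a\subseteq\bigcup b$ and $X\cap\bigcup a\in a$ for all $X\in b$.

\begin{theorem}[Woodin, see {\cite[Sections 2.5 and 2.7]{Larson}}]\label{thm:tower}
Let $\gamma$ be a Woodin cardinal.
\begin{enumerate}
\item A $\VV$-generic filter $H$ on $\Tow{\gamma}$ induces an elementary embedding $j:\VV\to M$ with $j(\omega_1)=\gamma$, where $M$ is transitive and closed under countable sequences in $\VV[H]$. A condition $a$ lies in $H$ if and only if $j[\bigcup a]\in j(a)$. Every element of $M$ has the form $j(F)(j[\VV_\eta])$ with $F\in\VV$ and $\eta<\gamma$.
\item If $\gamma<\delta$, then there is a condition $s_\gamma\in\Tow{\delta}$ that is compatible with every element of $\Tow{\gamma}$ and forces that the generic filter meets $\Tow{\gamma}$ in a $\VV$-generic filter.
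\item For every $a\in\Tow{\gamma}$, there is a partial order of size $\gamma$ (the full tower below $a$) whose generic extensions $\VV[H]$ have an elementary embedding $j:\VV\to M$ into a transitive class with $j(\gamma)=\gamma$, $\VV_\gamma^M=\VV_\gamma^{\VV[H]}$ and $j[\bigcup a]\in j(a)$.
\end{enumerate}
\end{theorem}

These embeddings move $U$ correctly. Indeed, let $\langle T,T'\rangle$ be a complementing pair. Then $p[T]\subseteq p[j(T)]$ and $p[T']\subseteq p[j(T')]$, and the projections of $j(T)$ and $j(T')$ are disjoint in all outer models. Hence
\begin{equation}\label{eq:trees}
p[T]=p[j(T)]\quad\text{and}\quad p[T']=p[j(T')]
\end{equation}
hold in every extension of $\VV[H]$ in which $p[T]$ and $p[T']$ are complements. This has the following consequence in case (iii), where $M$ and $\VV[H]$ have the same $\VV_\gamma$.

\begin{lemma}\label{lem:full}
In the situation of Theorem \ref{thm:tower}(iii), a partial order in $\VV_\gamma^M$ forces $\varphi(x)$ over $M$, with the predicate $j(U)$, if and only if it forces $\varphi(x)$ over $\VV[H]$. \qed
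\end{lemma}

\subsection{Extending generic filters}

We start with a standard fact about quotients. Suppose that a condition $d$ in a partial order $\DDD$ forces $\dot k$ to be a $\VV$-generic filter on $\CCC$. Call $b\in\CCC$ \emph{attainable below $d$} if for every $b'\leq b$, some extension of $d$ forces $b'\in\dot k$.

\begin{lemma}\label{lem:quotient}
\begin{enumerate}
\item The condition $d$ forces that every element of $\dot k$ has an attainable extension in $\dot k$.
\item Let $k$ be a $\VV$-generic filter on $\CCC$ that contains an attainable condition, and let $W$ be a generic extension of $\VV[k]$. In some generic extension of $W$, there is a $\VV$-generic filter $H$ on $\DDD$ with $d\in H$ and $\dot k^H=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions that are either attainable or forced by $d$ to lie outside $\dot k$ form a dense open set. This gives (i). The map $b\mapsto d\wedge\Vert b\in\dot k\Vert$ extends to a complete homomorphism of the Boolean completions, and it is injective below every attainable condition. For (ii), force over $W$ with the corresponding quotient by $k$.
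\end{proof}

Given a partial order $\AAA\in\VV_\delta$, let $\BBB=\AAA*\dot{\mathbb Q}_{{<}\delta}$, where the tower is computed in the extension by $\AAA$ and only names in $\VV_\delta$ are used. Thus $\BBB\subseteq\VV_\delta$. If $\gamma<\delta$ is a Woodin cardinal with $\AAA\in\VV_\gamma$, then $\BBB_\gamma=\BBB\cap\VV_\gamma$ is the iteration $\AAA*\dot{\mathbb Q}_{{<}\gamma}$. Elements of $\BBB_\gamma$ that are compatible in $\BBB$ are compatible in $\BBB_\gamma$. Since $\AAA$ preserves the Woodinness of $\gamma$ and $\delta$, Theorem \ref{thm:tower} yields the following.

\begin{enumerate}[label={\upshape(B\arabic*)},leftmargin=3pc]
\item There is $s_\gamma\in\BBB$ that is compatible with every element of $\BBB_\gamma$ and forces that the generic filter meets $\BBB_\gamma$ in a $\VV$-generic filter.
\item Let $g$ be $\VV$-generic for $\BBB$. Then $\delta=\omega_1^{\VV[g]}$, and $g\cap\VV_\gamma$ is $\VV$-generic for $\BBB_\gamma$ for unboundedly many Woodin cardinals $\gamma<\delta$. Every real in $\VV[g]$ has a name in $\VV_\delta$.
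\end{enumerate}

The last assertion holds because every real $r$ belongs to the generic ultrapower. If $F$ represents $r$, then $n\in r$ if and only if $\Set{X}{n\in F(X)}$ lies in the generic filter on the tower.

Given a set $X$ and a partial order $\CCC$, an \emph{$X$-generic filter on $\CCC$} is a filter on $X\cap\CCC$ that meets every dense subset of $\CCC$ belonging to $X$.

\begin{lemma}\label{lem:extend}
Let $\gamma$ be as above and let $X\prec\VV_{\delta+\omega}$ be countable with $\BBB,\gamma\in X$. Every $X$-generic filter $k$ on $\BBB_\gamma$ is contained in an $X$-generic filter on $\BBB$.
\end{lemma}

\begin{proof}
We may take $s_\gamma\in X$. Call $c\in\BBB_\gamma$ a \emph{reduction} of $b\leq s_\gamma$ if every extension of $c$ in $\BBB_\gamma$ is compatible with $b$. Let $c$ be a reduction of $b$ and let $D\subseteq\BBB$ be dense. Given $c'\leq c$, pick $b'\in D$ below $b$ and $c'$. By Lemma \ref{lem:quotient}(i) with $d=b'$, some extension of $c'$ is a reduction of $b'$. Hence the reductions of extensions of $b$ in $D$ are dense below $c$.

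We can therefore choose $s_\gamma=b_0\geq b_1\geq\ldots$ in $X$ such that each $b_n$ has a reduction in $k$ and every dense set in $X$ contains some $b_n$. Every element of $k$ is compatible with all $b_n$, so it belongs to the $X$-generic filter that they generate.
\end{proof}

\subsection{Self-generic models}

For countable elementary submodels $Z$ and $Z'$ of the same structure, write $Z\sqsubseteq Z'$ if $Z\subseteq Z'$ and $Z\cap\delta$ is an initial segment of $Z'\cap\delta$. In this case, $Z'\cap y=Z\cap y$ for every $y\in Z$ of size less than $\delta$.

Let $\Theta$ be a large regular cardinal. Let $\mathfrak H$ be an expansion of $\langle\HH{\Theta},\in,\delta\rangle$ in a countable language that includes a well-ordering. For countable $Z\prec\mathfrak H$, set $\delta_Z=\otp(Z\cap\delta)$ and
$$G_Z=\Set{a\in Z\cap\Tow{\delta}}{Z\cap\textstyle\bigcup a\in a}.$$
A set $a\in Z$ with $Z\cap y\in a\subseteq\Pc{y}$ for some $y\in Z$ is stationary in $\Pc{y}$. It follows that $G_Z$ is a filter on $Z\cap\Tow{\delta}$. We call $Z$ \emph{self-generic} if $G_Z$ is $Z$-generic. If $Z\sqsubseteq Z'$, then $G_Z\subseteq G_{Z'}$. Hence the union of a countable $\sqsubseteq$-chain of self-generic models is self-generic. The proof of the next lemma is the argument of Foreman, Magidor and Shelah \cite{FMS}.

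\begin{lemma}\label{lem:selfgeneric}
For every countable $Z\prec\mathfrak H$ and $\alpha<\omega_1$, there is a self-generic $Z'\sqsupseteq Z$ with $\delta_{Z'}>\alpha$.
\end{lemma}

\begin{proof}
Let $\mu\in Z$ be a normal measure on $\delta$ and let $\kappa\in\bigcap(\mu\cap Z)$. Then the Skolem hull of $Z\cup\{\kappa\}$ is a proper $\sqsubseteq$-extension of $Z$. By iterating this, we may assume that $\delta_Z>\alpha$. It now suffices to find, for a given dense set $D\in Z$, some $Z'\sqsupseteq Z$ with $G_{Z'}\cap D\neq\emptyset$. The lemma then follows by bookkeeping along a chain of length $\omega$.

Let $b$ be the set of countable $X\prec\VV_{\delta+1}$ for which there is no countable $Y\prec\VV_{\delta+1}$ such that $X\sqsubseteq Y$ and $Y\cap\bigcup a\in a$ for some $a\in D\cap Y$. Assume that $b$ is stationary. Let $i:\VV\to\VV'$ witness that $\delta$ is $|\VV_{\delta+2}|$-supercompact. Then $b\in i(\Tow{\delta})$, so there is $a\leq b$ in $i(D)$. In $\VV'$, pick a countable $Y\prec i(\VV_{\delta+1})$ with $a,i{\restriction}\VV_{\delta+1}\in Y$ and $Y\cap\bigcup a\in a$. Then $X=Y\cap\VV_{\delta+1}$ is in $b$. But $i(X)=i[X]\subseteq Y$ and $i(X)\cap i(\delta)=Y\cap\delta$. So $Y$ witnesses that $i(X)\notin i(b)$, a contradiction.

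Since $b\in Z$ is nonstationary, we have $Z\cap\VV_{\delta+1}\notin b$. Let $Y$ witness this and set
$$Z'=\Set{F(y)}{F\in Z\text{ is a function on }\VV_\delta,\ y\in Y\cap\VV_\delta}.$$
Then $Z\subseteq Z'\prec\mathfrak H$. Since $F\cap\VV_\delta\in Y$ for all $F\in Z$, we have $Z'\cap\VV_\delta=Y\cap\VV_\delta$. So $Z'$ is as required.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $Z$ be self-generic with transitive collapse $\pi$, and let $C\in Z$ be a subset of $\omega_1$. The generic ultrapower embedding of $\pi[Z]$ given by $\pi[G_Z]$ sends $\pi(C)$ to $C\cap\delta_Z$.
\end{lemma}

\begin{proof}
Let $\alpha\in Z\cap\delta$ and $a=\Set{X\in\Pc{\VV_{\alpha+\omega}}}{\otp(X\cap\alpha)\in C}$. The ordinal $\pi(\alpha)$ lies in the image of $\pi(C)$ if and only if $a\in G_Z$. This holds if and only if $\pi(\alpha)=\otp(Z\cap\alpha)$ lies in $C$.
\end{proof}

\section{Forcing with countable submodels of $\VV_{\delta+\omega}$}\label{sec:models}

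In this section, we fix a partial order $\AAA\in\VV_\delta$ and an $\AAA$-name $\dot C$ for a subset of the $\omega_1$ of the extension. Let $\BBB$ be as above and set $\theta=\delta+\omega$. Let $\dot A\in\VV_{\delta+1}$ be a $\BBB$-name for the image of $\dot C$ under the embedding given by the second factor. So $\dot A$ names a subset of $\delta$.

\begin{definition}
The partial order $\PPP$ consists of all pairs $q=\langle X,g\rangle$ such that $X\prec\VV_\theta$ is countable, $\BBB,\dot A\in X$ and $g$ is an $X$-generic filter on $\BBB$. We set $\langle X',g'\rangle\leq\langle X,g\rangle$ if $X\sqsubseteq X'$ and $g\subseteq g'$. We define $\alpha_q=\otp(X\cap\delta)$ and
$$A_q=\Set{\otp(X\cap\alpha)}{\alpha\in X\cap\delta\text{ and some element of $g$ forces }\check\alpha\in\dot A}.$$
\end{definition}

Taking unions shows that $\PPP$ is $\sigma$-closed. If $q'\leq q$, then $A_{q'}\cap\alpha_q=A_q$. So a generic filter $G$ yields a set $A_G=\bigcup_{q\in G}A_q\subseteq\omega_1$ with $A_G\cap\alpha_q=A_q$ for all $q\in G$.

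Fix a $\PPP$-name $\dot f$ for a tuple of functions on $\omega_1$, of the arities required by $\sigma$, that is forced to be a counterexample to $A_G$ if there is one. By Lemma \ref{lem:normal} and the definition of $S$,
\begin{equation}\label{eq:counter}
\text{if $A_q\cap\omega\notin S$, then $q$ forces that $\dot f$ is a counterexample to $A_G$.}
\end{equation}
We call $q$ \emph{complete} if it decides the values of $\dot f$ on all arguments below $\alpha_q$. In this case, $\vec f_q$ denotes the tuple of decided functions. Their values are countable ordinals, not necessarily below $\alpha_q$. The complete conditions are dense: if $q_{n+1}\leq q_n$ decides $\dot f$ on all arguments below $\alpha_{q_n}$ for each $n<\omega$, then the union of these conditions is complete.

The following observation is the reason for our choice of $\theta$.

\begin{lemma}\label{lem:cone}
Let $\calS$ be a set of countable elementary submodels of $\VV_\theta$. If every countable subset of $\VV_\theta$ is contained in an element of $\calS$, then $\calS$ is stationary in $\Pc{\VV_\theta}$.
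\end{lemma}

\begin{proof}
Let $F:[\VV_\theta]^{{<}\omega}\to\VV_\theta$. Then $F$ is the union of the functions $F_n=F\cap\VV_{\delta+n}$, and each $F_n$ is an element of $\VV_\theta$. Any $X\in\calS$ that contains all $F_n$ is closed under $F$.
\end{proof}

We call $Y\prec\VV_\theta$ \emph{full} if $\AAA,\BBB,\dot A\in Y$, the set $\kappa_Y=Y\cap\delta$ is a Woodin cardinal below $\delta$, and the transitive collapse of $Y$ is $\VV_{\kappa_Y+\omega}$. Such models appear in Magidor's characterization of supercompactness \cite{Magidor}. The inverse $e_Y$ of the collapse sends $\kappa_Y$ to $\delta$ and is the identity on $\VV_{\kappa_Y}=Y\cap\VV_\delta$. In particular, every dense subset $D$ of $\BBB_{\kappa_Y}$ is the intersection of $Y$ with the dense set $e_Y(D)\in Y$ of $\BBB$. The same holds for $\Tow{\kappa_Y}$ and $\Tow{\delta}$.

Let $i:\VV\to\VV'$ witness that $\delta$ is $|\VV_{\theta+1}|$-supercompact, and let $\calU$ be the normal fine measure on $\mathcal P_\delta(\VV_\theta)$ derived from $i[\VV_\theta]$. Then $\calU$-almost every $Y$ is full. Moreover, if $\calS$ is stationary in $\Pc{\VV_\theta}$, then $i(\calS)$ contains $i[X]$ for all $X\in\calS$. Hence
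\begin{equation}\label{eq:reflect}
\text{$\calS\cap\Pc{Y}$ is stationary in $\Pc{Y}$ for $\calU$-almost all $Y$.}
\end{equation}

The main lemma says that initial segments of a true generic filter on $\BBB$ become complete conditions in suitable generic ultrapowers of $\VV$.

\begin{lemma}\label{lem:main}
Let $g$ be $\VV$-generic for $\BBB$, let $\kappa<\delta$ be Woodin in $\VV$, let $H\in\VV[g]$ be $\VV$-generic for $\Tow{\kappa}$, and let $Y_0\in\mathcal P_\delta(\VV_\theta)^\VV$. Then there is a full $Y\in\VV$ with $Y_0\subseteq Y$ such that some generic extension of $\VV[g]$ contains a $\VV$-generic filter $H'$ on $\Tow{\delta}$ with the following properties.
\begin{enumerate}
\item $H\subseteq H'$.
\item If $j:\VV\to M$ is induced by $H'$, then $\langle j[Y],j[g\cap Y]\rangle$ is an element of $M$ and a complete condition of $j(\PPP)$ in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
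Assume otherwise. The set $H$ is hereditarily countable in $\VV[g]$, so it is coded by a real. By (B2), this real has a name $\dot r\in\VV_\delta$. Let $b\in g$ force that $\dot r$ codes a $\VV$-generic filter on $\Tow{\kappa}$ for which the conclusion fails with $Y_0$. By (B2) again, there is a Woodin cardinal $\gamma<\delta$ such that $\AAA,b,\dot r,\kappa\in\VV_\gamma$ and $g\cap\VV_\gamma$ is $\VV$-generic for $\BBB_\gamma$.

\begin{claim*}
In $\VV$, there are an ordinal $\gamma+1<\eta<\delta$, a condition $c\in\Tow{\delta}$ with $\bigcup c=\VV_\eta$ and a function $F$ on $c$ with the following properties.
\begin{itemize}
\item $F(X)$ is an $X$-generic filter on $\BBB_\gamma$ for every $X\in c$.
\item Let $H'\ni c$ be $\VV$-generic for $\Tow{\delta}$ with embedding $j$, and define $k_0$ by $j[k_0]=j(F)(j[\VV_\eta])$. Then $b\in k_0$, and $\dot r^{k_0}$ codes $H'\cap\VV_\kappa$.
\end{itemize}
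\end{claim*}

\begin{proof}
By Theorem \ref{thm:tower}(ii) and Lemma \ref{lem:quotient}, some generic extension $W$ of $\VV[g]$ contains a $\VV$-generic filter $H_1$ on $\Tow{\delta}$ with $H_1\cap\VV_\kappa=H$. Let $j_1:\VV\to M_1$ be the induced embedding.

Consider the statement that there is a $\VV$-generic filter $k_0$ on $\BBB_\gamma$ such that $b\in k_0$ and $\dot r^{k_0}$ codes $H$. Since $\VV_{\gamma+1}$ is countable in $\VV[H_1]$, this is a $\Sigma^1_1$-statement about a real of $\VV[H_1]$. It holds in $W$, as witnessed by $g\cap\VV_\gamma$. So it has a witness $k_0\in\VV[H_1]$.

By the closure of $M_1$, we have $j_1[k_0]\in M_1$, say $j_1[k_0]=j_1(F)(j_1[\VV_\eta])$ with $\eta>\gamma+1$. This is a $j_1[\VV_\eta]$-generic filter on $j_1(\BBB_\gamma)$. Hence the first property holds on a set in $H_1$, and some condition in $H_1$ forces the second. Take a common extension $c$ of these conditions and increase $\eta$ so that $\bigcup c=\VV_\eta$.
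\end{proof}

Work in $\VV$. Let $\calS$ be the set of all $X$ such that $X\cap\VV_\eta\in c$ and there is a complete condition $\langle X,g'\rangle$ with $F(X\cap\VV_\eta)\subseteq g'$.

\begin{claim*}
$\calS$ is stationary in $\Pc{\VV_\theta}$.
\end{claim*}

\begin{proof}
Since $c$ is stationary, every countable subset of $\VV_\theta$ is contained in a countable $X\prec\VV_\theta$ with $\BBB,\dot A,\gamma,\eta\in X$ and $X\cap\VV_\eta\in c$. By Lemma \ref{lem:extend}, there is a condition $\langle X,g_0\rangle$ with $F(X\cap\VV_\eta)\subseteq g_0$. Let $\langle X',g'\rangle$ be a complete extension of it. Since $\eta\in X\sqsubseteq X'$, we have $X'\cap\VV_\eta=X\cap\VV_\eta$, and hence $X'\in\calS$. Now apply Lemma \ref{lem:cone}.
\end{proof}

By \eqref{eq:reflect}, there is a full $Y\supseteq Y_0\cup\{\eta\}$ such that $\calS\cap\Pc{Y}$ is stationary in $\Pc{Y}$. Set $\nu=\kappa_Y$ and
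$$d=\Set{e_Y^{-1}[X]}{X\in\calS\cap\Pc{Y}}.$$
Then $d$ is stationary in $\Pc{\VV_{\nu+\omega}}$, so it is a condition in $\Tow{\delta}$ below $c$.

Let $H'\ni d$ be $\VV$-generic with embedding $j:\VV\to M$, and define $k_0$ as in the first claim. Then $j[Y]\in j(\calS)$. Hence there is $k\subseteq\BBB\cap Y=\BBB_\nu$ in $\VV[H']$ such that $k_0\subseteq k$ and $\langle j[Y],j[k]\rangle$ is a complete condition of $j(\PPP)$. Since $Y$ is full, $k$ is $\VV$-generic for $\BBB_\nu$. Since $k_0$ is $\VV$-generic for $\BBB_\gamma$, we have $k\cap\VV_\gamma=k_0$. This shows that there is a name $\dot k$ for which $d$ forces:
\begin{itemize}
\item $\dot k$ is a $\VV$-generic filter on $\BBB_\nu$ that contains $b$;
\item the evaluation of $\dot r$ by $\dot k$ codes $H'\cap\VV_\kappa$;
\item $\langle j[Y],j[\dot k]\rangle$ is a complete condition of $j(\PPP)$.
\end{itemize}

By Lemma \ref{lem:quotient}(i), some $b'\leq b$ in $\BBB_\nu$ is attainable below $d$. By (B1), there is a $\VV$-generic filter $g^*$ on $\BBB$ that contains $b'$ and $s_\nu$. Then $g^*\cap Y$ is $\VV$-generic for $\BBB_\nu$. By Lemma \ref{lem:quotient}(ii), some generic extension of $\VV[g^*]$ contains a $\VV$-generic $H'\ni d$ with $\dot k^{H'}=g^*\cap Y$. The real $\dot r^{g^*}$ codes $H'\cap\VV_\kappa$. So $Y$ and $H'$ satisfy the conclusion of the lemma for $g^*$ and the filter coded by $\dot r^{g^*}$. This contradicts $b\in g^*$.
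\end{proof}

\section{$\Sigma_2$-maximality}\label{sec:max}

We now prove a strengthening of Theorem \ref{thm:max} that also applies to reals outside $\VV$.

\begin{theorem}\label{thm:transfer}
Let $H^*$ be $\VV$-generic for $\Tow{\delta}$ with embedding $j^*:\VV\to M^*$. Let $h\in\VV[H^*]$ be $\VV$-generic for a partial order $\AAA\in\VV_\delta$. If $x$ is a real in $\VV[h]$ and $\varphi(x)$ holds in $\VV[h]$, then $x\in j^*(S)$.
\end{theorem}

\begin{proof}
Every element of $\VV_\delta[h]$ is countable in $\VV[H^*]$. So $\VV[H^*]$ contains a $\VV[h]$-generic filter on $\Col{\omega_1}{\RRR}^{\VV[h]}$. By Lemma \ref{lem:persist}, we may therefore assume that $\CH$ holds in $\VV[h]$.

From now on we work in $\VV[h]$. The symbols $\VV_\eta$, $\PPP$, $\calU$ and $S$ continue to denote objects of $\VV$. Pick $C\subseteq\omega_1$ such that $C\cap\omega=x$ and there is no counterexample to $C$. Let $\dot C$ be a name for $C$, and use $\AAA$ and $\dot C$ to define the objects of Section \ref{sec:models} in $\VV$. Assuming $x\notin j^*(S)$, we will construct a counterexample to $C$.

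Using $\CH$, fix $R\subseteq\omega_1$ such that every real equals $\Set{n}{\omega\cdot\alpha+n\in R}$ for some $\alpha<\omega_1$. Fix a $\delta$-complementing pair $\langle T,T'\rangle\in\VV$ for $U$. Let $\Theta$ be a regular cardinal so large that Lemma \ref{lem:main} and Theorem \ref{thm:tower}(i) for $\delta$ hold over $\HH{\Theta}^\VV$. Let $\mathfrak H$ be the expansion of $\HH{\Theta}$ by a well-ordering, a predicate for $\HH{\Theta}^\VV$ and constants for $h$, $C$, $R$ and the objects of $\VV$ fixed so far. Since $\delta$ is supercompact in $\VV[h]$, Lemmas \ref{lem:selfgeneric} and \ref{lem:trace} apply to $\mathfrak H$ and the tower of $\VV[h]$.

Given a countable $Z\prec\mathfrak H$, let $N_Z$ be the transitive collapse of $Z\cap\VV$. We use bars for images under the collapse. The collapse of $Z$ is $N_Z[\bar h]$. If $Z$ is self-generic, then $\bar h$ and the collapse of $G_Z$ combine to an $N_Z$-generic filter $g_Z$ on $\bar\BBB$. By Lemma \ref{lem:trace},
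\begin{equation}\label{eq:trace}
\text{$g_Z$ evaluates the collapse of $\dot A$ to $C\cap\delta_Z$, and $R\cap\delta_Z\in N_Z[g_Z]$.}
\end{equation}
If $Z\sqsubseteq Z'$, then the inclusion induces an elementary embedding $i:N_Z\to N_{Z'}$. It is the identity on sets of rank less than $\delta_Z$, and the two models contain the same such sets. If both $Z$ and $Z'$ are self-generic, then $g_Z\subseteq g_{Z'}$.

A \emph{state} is a pair $\langle Z,H\rangle$ such that $Z\prec\mathfrak H$ is countable and self-generic, and $H$ is an $N_Z$-generic filter on $(\Tow{\delta_Z})^{N_Z}$. It determines an elementary embedding $j:N_Z\to M$ into a countable transitive model. We write $\langle Z,H\rangle\sqsubseteq\langle Z',H'\rangle$ if $Z\sqsubseteq Z'$ and $H\subseteq H'$. In this case, \L o\'s' theorem shows that
$$\hat\imath\bigl(j(F)(j[\VV_\eta^{N_Z}])\bigr)=j'(i(F))(j'[\VV_\eta^{N_Z}])\qquad(F\in N_Z,\ \eta<\delta_Z)$$
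defines an elementary embedding $\hat\imath:M\to M'$ with $\hat\imath\circ j=j'\circ i$. Like every elementary embedding between such models, it fixes all sets that are hereditarily countable in $M$, and $\hat\imath(y)=\hat\imath[y]$ whenever $y$ is countable in $M$.

\begin{claim*}
There is a state $\langle Z,H\rangle$ with $x\in M\setminus j(\bar S)$.
\end{claim*}

\begin{proof}
The model $\VV[H^*]$ is a generic extension of $\VV[h]$, and $x\in M^*\setminus j^*(S)$. So $\mathfrak H$ satisfies that some partial order adds a $\VV$-generic filter on $\Tow{\delta}^\VV$ with this property. Take any self-generic $Z$ and force with the collapse of such a partial order over the countable model $N_Z[\bar h]$.
\end{proof}

\begin{claim*}
The coordinatewise union $\langle Z,H\rangle$ of a countable $\sqsubseteq$-chain of states $\langle Z_\xi,H_\xi\rangle$ is a state that extends all of them.
\end{claim*}

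\begin{proof}
The model $Z$ is self-generic. The tower of $N_Z$ is the union of the towers of the models $N_{Z_\xi}$, so $H$ is a filter on it. Every dense subset in $N_Z$ has the form $i(D)$ for a dense set $D$ in some $N_{Z_\xi}$. Since $D\subseteq i(D)$, it is met by $H_\xi$.
\end{proof}

\begin{claim*}
For every state $\langle Z,H\rangle$, there are a state $\langle Z',H'\rangle\sqsupseteq\langle Z,H\rangle$ and a set $Y$ that is full in $N_{Z'}$ such that $i[\VV_{\delta_Z+\omega}^{N_Z}]\subseteq Y$ and
$$\langle j'[Y],j'[g_{Z'}\cap Y]\rangle$$
is a complete condition of $j'(\bar\PPP)$ in $M'$.
\end{claim*}

\begin{proof}
Since $\AAA$ is small, $\calU$ generates a $\delta$-complete normal fine ultrafilter on $\mathcal P_\delta(\VV_\theta)^\VV$ in $\VV[h]$. Pick $Y_0$ in the intersection of all sets of this ultrafilter that belong to $Z$. Then $Y_0$ is full in $\VV$. Set $\kappa=\kappa_{Y_0}$ and let $Z_1$ be the Skolem hull of $Z\cup\{Y_0\}$. Its elements are the values $F(Y_0)$ of functions $F\in Z$. So normality and fineness give
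$$Z_1\cap Y_0=Z\cap\VV_\theta.$$
In particular, $Z_1\cap\kappa=Z\cap\delta$ and $Z\sqsubseteq Z_1$.

The set $H$ is hereditarily countable, so it is coded by a real that occurs as a block of $R$. By Lemma \ref{lem:selfgeneric}, there is a self-generic $Z'\sqsupseteq Z_1$ such that this block lies below $\delta_{Z'}$. Then $H\in N_{Z'}[g_{Z'}]$ by \eqref{eq:trace}. Since $Z'\cap Y_0=Z_1\cap Y_0$, the collapse of $Z'$ sends $\kappa$ to $\delta_Z$ and $Y_0$ to $\bar Y_0=i[\VV_{\delta_Z+\omega}^{N_Z}]$. So $\delta_Z$ is Woodin in $N_{Z'}$.

We check that $H$ is generic over $N_{Z'}$. Let $D\in Z'\cap\VV$ be dense in $\Tow{\kappa}^\VV$. Then $e_{Y_0}(D)$ is dense in $\Tow{\delta}^\VV$ and lies in $Z'\cap Y_0\subseteq Z$. Since $D\cap Z'=e_{Y_0}(D)\cap Z$, the image of $D$ in $N_{Z'}$ equals the image of $e_{Y_0}(D)$ in $N_Z$. So it is met by $H$.

Now apply Lemma \ref{lem:main} over $N_{Z'}$ to $g_{Z'}$, $\delta_Z$, $H$ and $\bar Y_0$. Since $N_{Z'}[g_{Z'}]$ is countable, the required generic extension of it exists in $\VV[h]$. This yields $Y$ and $H'$.
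\end{proof}

Using these claims, we construct a continuous $\sqsubseteq$-chain of states $\langle Z_\xi,H_\xi\rangle$ for $\xi<\omega_1$. We start with the state from the first claim and apply the last claim at every successor step. Write $j_\xi:N_\xi\to M_\xi$ for the associated embeddings, and $i_{\xi,\zeta}$ and $\hat\imath_{\xi,\zeta}$ for the connecting maps. Let $Y_\xi\in N_{\xi+1}$ be the full set obtained at step $\xi+1$, and define
$$\kappa_\xi=Y_\xi\cap\delta_{Z_{\xi+1}},\qquad k_\xi=g_{Z_{\xi+1}}\cap Y_\xi,\qquad q_\xi=\langle j_{\xi+1}[Y_\xi],j_{\xi+1}[k_\xi]\rangle.$$
We have $\delta_{Z_\xi}\leq\kappa_\xi<\delta_{Z_{\xi+1}}$, so the ordinals $\kappa_\xi$ are increasing and cofinal in $\omega_1$.

In $M_{\xi+1}$, we have $\alpha_{q_\xi}=\kappa_\xi$. The filter $k_\xi$ decides the collapse of $\dot A$ below $\kappa_\xi$ and is contained in $g_{Z_{\xi+1}}$. So \eqref{eq:trace} gives
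$$A_{q_\xi}=C\cap\kappa_\xi.$$
In particular, $A_{q_\xi}\cap\omega=x$. The elementarity of $\hat\imath_{0,\xi+1}$ gives $x\notin j_{\xi+1}(\bar S)$. Hence \eqref{eq:counter} applies to $q_\xi$ in $M_{\xi+1}$. Let $\vec f_\xi$ be the tuple $\vec f_{q_\xi}$ computed in $M_{\xi+1}$.

\begin{claim*}
If $\xi<\zeta<\omega_1$, then the functions $\vec f_\zeta$ extend the functions $\vec f_\xi$.
\end{claim*}

\begin{proof}
Set $i=i_{\xi+1,\zeta+1}$, $\hat\imath=\hat\imath_{\xi+1,\zeta+1}$ and $j=j_{\zeta+1}$. Both components of $q_\xi$ are countable in $M_{\xi+1}$, so
$$\hat\imath(q_\xi)=\langle j[i[Y_\xi]],j[k_\xi]\rangle.$$
Since $i$ factors through $N_\zeta$, the choice of $Y_\zeta$ ensures $i[Y_\xi]\subseteq Y_\zeta$. Moreover, $k_\xi\subseteq k_\zeta$, and $j[\kappa_\xi]$ is an initial segment of $j[\kappa_\zeta]$. Hence $q_\zeta\leq\hat\imath(q_\xi)$ in $j(\bar\PPP)$. Since $\vec f_\xi$ is hereditarily countable in $M_{\xi+1}$, it is fixed by $\hat\imath$. So it is the tuple decided by $\hat\imath(q_\xi)$.
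\end{proof}

Let $\vec f$ be the coordinatewise union of the tuples $\vec f_\xi$. It consists of total functions on $\omega_1$. We show that it is a counterexample to $C$.

Consider an instance of the universal sentence $\sigma$. Choose $\xi$ such that the values of all terms in this instance, as computed by $\vec f$, lie below $\kappa_\xi$. In $M_{\xi+1}$, the condition $q_\xi$ forces this instance by \eqref{eq:counter}. It also decides all relevant values in accordance with $C$ and $\vec f$. So the instance holds in $\langle\omega_1,<,C,\vec f\,\rangle$.

Finally, let $\alpha<\kappa_\xi$ and $r=\Set{n}{f_0(\alpha,n)=0}$. Then $r\in M_{\xi+1}$. By \eqref{eq:counter}, we have $f_1(\alpha)=0$ if and only if $r\in p[j_{\xi+1}(\bar T)]$. By \eqref{eq:trees}, applied in $N_{\xi+1}[H_{\xi+1}]$, it follows that $r\in p[\bar T]$ if $f_1(\alpha)=0$, and $r\in p[\bar T']$ otherwise. Since $p[\bar T]\subseteq p[T]$ and $p[\bar T']\subseteq p[T']$, we conclude that $r\in U$ if and only if $f_1(\alpha)=0$.

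Thus $\vec f$ is a counterexample to $C$ in $\VV[h]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Suppose that $x\in\VV$ and $\varphi(x)$ is forceable. By Lemma \ref{lem:small}(i), it is forced by some $\AAA\in\VV_\delta$. Let $H^*$ be $\VV$-generic for $\Tow{\delta}$ with embedding $j^*$. Then $\VV[H^*]$ contains a $\VV$-generic filter on $\AAA$, and Theorem \ref{thm:transfer} gives $j^*(x)=x\in j^*(S)$. So $x\in S$, and the theorem follows from Lemma \ref{lem:small}(ii).
\end{proof}

\section{Definable sets of reals and absoluteness}\label{sec:applications}

\subsection{$\Sigma_2$-definable sets of reals}

\begin{lemma}\label{lem:ub}
The set $S$ is universally Baire.
\end{lemma}

\begin{proof}
Since $\VV_\delta\prec_{\Sigma_2}\VV$, it suffices to show that $F^{-1}[S]$ has the Baire property for every infinite $\lambda<\delta$ and every continuous map $F$ from ${}^\omega\lambda$ to the reals. Let $\CCC={}^{{<}\omega}\lambda$, and let $\dot x$ be the canonical $\CCC$-name for the value of $F$ at the generic sequence. Let $\Phi$ be the statement that some partial order of size less than $\delta$ forces $\varphi(\dot x)$. Let $D^+$ and $D^-$ be the sets of conditions in $\CCC$ that force $\Phi$ and $\neg\Phi$, respectively. Fix a limit ordinal $\eta<\delta$ with $\CCC,\dot x\in\VV_\eta$.

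\begin{claim*}
For club many countable $X\prec\VV_\eta$ and all $X$-generic filters $h$ on $\CCC$, we have $\dot x^h\in S$ if and only if $h$ meets $D^+$.
\end{claim*}

\begin{proof}
Otherwise there is a stationary set $c\subseteq\Pc{\VV_\eta}$ and an assignment of $X$-generic filters $h(X)$ to the elements $X$ of $c$ such that one of the following holds for all $X\in c$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item $h(X)$ meets $D^+$ and $\dot x^{h(X)}\notin S$.
\item $h(X)$ meets $D^-$ and $\dot x^{h(X)}\in S$.
\end{enumerate}
Given a generic embedding $j$ with $j[\VV_\eta]\in j(c)$, define $h_0$ by $j[h_0]=j(h)(j[\VV_\eta])$ and set $x=\dot x^{h_0}$. Then $h_0$ is $\VV$-generic for $\CCC$, and $x$ is also the evaluation of $j(\dot x)$ by $j[h_0]$.

In case (a), let $j$ be induced by a $\VV$-generic filter $H\ni c$ on $\Tow{\delta}$. Then $x\notin j(S)$ and $\Phi$ holds in $\VV[h_0]$. Since all elements of $\VV_\delta[h_0]$ are countable in $\VV[H]$, we can find $h_1\in\VV[H]$ that is generic over $\VV[h_0]$ for a partial order in $\VV_\delta[h_0]$ forcing $\varphi(x)$. Theorem \ref{thm:transfer}, applied to $h_0*h_1$, gives $x\in j(S)$, a contradiction.

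In case (b), use Lemma \ref{lem:small}(i) to find $\beta<\delta$ such that for every $y\in S$, some partial order in $\VV_\beta$ forces $\varphi(y)$. Let $\gamma<\delta$ be a Woodin cardinal above $\beta$ and $\eta$, and obtain $j:\VV\to M\subseteq\VV[H]$ by applying Theorem \ref{thm:tower}(iii) to $c$. Then $x\in j(S)$ and $j(\beta)<\gamma$. By Lemma \ref{lem:full}, a partial order of size less than $\gamma$ forces $\varphi(x)$ over $\VV[H]$. But $\VV[H]$ is an extension of $\VV[h_0]$ by a partial order of size less than $\delta$. So $\Phi$ holds in $\VV[h_0]$, although $h_0$ meets $D^-$.
\end{proof}

Fix a function such that every countable subset of $\VV_\eta$ closed under it belongs to the club from the claim. For $t\in\CCC$, let $X_t$ be the closure of the set of initial segments of $t$ under this function, and fix an enumeration of $X_t$ of length $\omega$. Given $m,n<\omega$, consider the set of $s\in{}^\omega\lambda$ with the following property: if the $m$-th element of $X_{s\restriction n}$ is a dense subset of $\CCC$, then it contains an initial segment of $s$. This set is dense and open. If $s$ lies in all these sets, then its initial segments form an $X$-generic filter for $X=\bigcup_n X_{s\restriction n}$. By the claim, $F^{-1}[S]$ agrees on a comeager set with the open set generated by $D^+$.
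\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ub}]
By Lemma \ref{lem:small}(ii), the set defined by $\varphi$ in $\VV[K]$ is $S$. It is universally Baire in $\VV$ by Lemma \ref{lem:ub}. Since $K$ adds no reals, the same trees witness this in $\VV[K]$. A set defined from a real parameter is a continuous preimage of a set defined without one, so it is universally Baire as well. Finally, no well-ordering of the reals has the Baire property.
\end{proof}

\subsection{$\Sigma^2_2$-absoluteness}

The first paragraph of the next proof is Woodin's argument for the generic invariance of $\Omega$-validity (see \cite{KW}).

\begin{proof}[Proof of Theorem \ref{thm:abs}]
(i) Let $W$ be an extension of $\VV$ by a partial order $\CCC$. Every statement that is forceable over $W$ is forceable over $\VV$. Conversely, suppose that $x\in\VV$ and $\varphi(x)$ holds in a generic extension $\VV[h]$. Let $p\in\CCC$. Over $\VV[h]$, apply Theorem \ref{thm:tower}(iii) to a large Woodin cardinal and the condition $\Pc{\mathcal P(\CCC)^\VV}$. By elementarity and Lemma \ref{lem:full}, $\varphi(x)$ holds in the resulting extension $\VV[h][H]$. Since $\mathcal P(\CCC)^\VV$ is countable there, this model is a generic extension of $\VV[k]$ for some $\VV$-generic filter $k\ni p$ on $\CCC$. So some extension of $p$ forces that $\varphi(x)$ is forceable. As $p$ was arbitrary, $\varphi(x)$ is forceable over $W$.

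There are supercompact cardinals in $W$. By Theorem \ref{thm:max}, applied in $W$, some $\sigma$-closed partial order forces $\varphi(x)$ over $W$. Hence so does $\Col{\omega_1}{\lambda}^W$ for all large $\lambda$.

(ii) By (i), the $\Sigma_2$-sentences about $\HH{\omega_2}$ that hold in a generic extension satisfying $\Diamond_\sigma$ are exactly those that are forceable over $\VV$. Since $\Diamond_\sigma$ implies $\CH$, this covers all $\Sigma^2_2$-sentences.
\end{proof}

\section{Open questions}\label{sec:questions}

The conditions of $\PPP$ range over all countable elementary submodels of $\VV_{\delta+\omega}$, and Lemma \ref{lem:cone} depends on this. Our argument therefore does not produce a forcing of size continuum. What remains of Woodin's problem is the following.

\begin{question}
Assume that there is a proper class of supercompact cardinals. Does $\Diamond_G$ imply $\Diamond_\sigma$?
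\end{question}

The maximality theorem of \cite{KLZ} needs only a measurable Woodin cardinal, while our proof of Lemma \ref{lem:main} reflects stationary subsets of $\Pc{\VV_{\delta+\omega}}$ to full models.

\begin{question}
Let $\delta$ be a measurable Woodin cardinal. Does $\Col{\omega_1}{{<}\delta}$ force every $\Sigma_2$-statement that is forced by a partial order in $\VV_\delta$?
\end{question}

Finally, Theorem \ref{thm:ub} leaves the next level of definability open.

\begin{question}
Is it consistent that $\delta$ is supercompact and $\Col{\omega_1}{{<}\delta}$ forces that some well-ordering of the reals is $\Sigma_3$-definable over $\HH{\omega_2}$ without parameters?
\end{question}

\end{document}
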